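\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\hf}{\widehat{f}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title{Ball quotients and K\"ahler subgroups of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\ge 3$ we find a cocompact lattice in $\PU(n,1)$ containing the fundamental group of a smooth projective variety which is of type $\F_{n-1}$ but not of type $\F_n$. Thus Brady's question on subgroups of hyperbolic groups has a positive answer within the class of K\"ahler groups, and a K\"ahler subgroup of a hyperbolic group need not be hyperbolic. The proof extends an argument of Nicol\'as and Py from irrational pencils to maps into complex tori, and applies it to maps from arithmetic ball quotients to abelian varieties with complex multiplication.
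\end{abstract}

\renewcommand{\abstractname}{R\'esum\'e}
\begin{abstract}
Pour tout $n\ge 3$, un r\'eseau cocompact convenable de $\PU(n,1)$ contient le groupe fondamental d'une vari\'et\'e projective lisse qui est de type $\F_{n-1}$ sans \^etre de type $\F_n$. Un sous-groupe k\"ahl\'erien d'un groupe hyperbolique n'est donc pas toujours hyperbolique.
\end{abstract}

\section{Introduction}

\subsection{Finiteness properties, K\"ahler groups and hyperbolic groups}

A group has type $\F_\ell$ when it admits a classifying space with finitely many cells of dimension at most $\ell$. Its rational homology is then finite dimensional up to degree $\ell$. Hyperbolic groups have type $\F_\ell$ for all $\ell$, but their subgroups may not. Brady~\cite{brady} asked whether, for each $n$, some hyperbolic group has a subgroup of type $\F_{n-1}$ but not $\F_n$. Such subgroups were found by Rips~\cite{rips} for $n=2$, by Brady for $n=3$, by Llosa Isenrich, Martelli and Py~\cite{lmp} for $n=4$, and by Llosa Isenrich and Py~\cite{lp1} for all $n$.

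The same behavior occurs among \emph{K\"ahler groups}, the fundamental groups of compact K\"ahler manifolds, and even among \emph{projective groups}, the fundamental groups of smooth projective varieties. For each $n\ge 3$, Dimca, Papadima and Suciu~\cite{dps} built a projective group of type $\F_{n-1}$ but not $\F_n$. Their examples, like the later ones of~\cite{llosa1,np}, sit inside direct products and contain free abelian subgroups of rank at least $n/2$. None of them embeds in a hyperbolic group. This leaves the K\"ahler version of Brady's question.

\medskip
\noindent\textbf{Question.} \emph{Given $n\ge 3$, can a hyperbolic group contain a K\"ahler group of type $\F_{n-1}$ but not $\F_n$? Can it contain any K\"ahler group that is not hyperbolic?}
\medskip

To our knowledge both parts were open. We answer them positively. The restriction $n\ge 3$ is necessary, since K\"ahler groups are finitely presented.

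\medskip
\noindent\textbf{Notations.} The letter $X$ stands for a compact connected complex manifold of dimension $n\ge 2$. An \emph{irrational pencil} on $X$ is a holomorphic surjection, with connected fibers, onto a closed Riemann surface of positive genus. Given a holomorphic map $f$ from $X$ to a Riemann surface or to a complex torus, $\Lambda$ is the kernel of the induced map $f_*$ on fundamental groups. The unit ball of $\C^n$ is denoted by $\B$. Lattices of the simplest type in $\PU(n,1)$ are defined in Section~\ref{lattices}.
\medskip

The two earlier results closest to ours are the following.

\begin{thm}[Dimca--Papadima--Suciu~\cite{dps}, Nicol\'as--Py~\cite{np}]\label{pencils}
Let $X$ be aspherical of dimension $n\ge 3$, and let $f$ be an irrational pencil on $X$ whose critical set is finite and nonempty. Then $\Lambda$ is the fundamental group of a smooth fiber, it is of type $\F_{n-1}$, and $H_n(\Lambda,\Q)$ is infinite dimensional.
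\end{thm}

\begin{thm}[Llosa Isenrich--Py~\cite{lp1}]\label{lp}
Let $n\ge 2$. Every cocompact arithmetic lattice of the simplest type in $\PU(n,1)$ has a finite index subgroup which maps onto $\Z$ with kernel of type $\F_{n-1}$ but not $\F_n$.
\end{thm}

\begin{rem}\label{notkahler}
The kernels in Theorem~\ref{lp} are never K\"ahler. Let $\Gamma$ be a torsion-free cocompact lattice, and suppose that the kernel of a surjection $\Gamma\to\Z$ is the fundamental group of a compact K\"ahler manifold $Z$. Its inclusion in $\Gamma$ is induced by a harmonic map $Z\to\Gamma\backslash\B$. By~\cite[\S 7]{ct}, this map is holomorphic or antiholomorphic, or else it factors through a circle or a Riemann surface. A factorization is impossible, because $\pi_1(Z)$ has cohomological dimension at least $2n-1\ge 3$. Hence the kernel of $H^1(\Gamma,\R)\to H^1(Z,\R)$ is a Hodge substructure and has even dimension. But that kernel is a line. The case of a lattice with torsion follows by passing to a finite index subgroup.
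\end{rem}

Theorem~\ref{lp} is proved with holomorphic $1$-forms that have finitely many zeros. The periods of such a form are usually dense in $\C$, and then there is no pencil to which Theorem~\ref{pencils} could be applied. We will obtain forms with finitely many zeros that do come from holomorphic maps to tori of small dimension.

\subsection{Maps to complex tori and Betti numbers}\label{tori}

Our answer to the Question is the following.

\begin{main}\label{A}
For every $n\ge 3$, some torsion-free cocompact lattice in $\PU(n,1)$ contains a projective group $\Lambda$ of type $\F_{n-1}$ such that $H_n(\Lambda,\Q)$ is infinite dimensional. In particular, $\Lambda$ is a K\"ahler subgroup of a hyperbolic group, and it is neither of type $\F_n$ nor hyperbolic.
\end{main}

The finiteness properties come from a general statement. Let $f:X\to A=\C^m/L$ be a holomorphic map to a complex torus, with $f_*:\pi_1(X)\to L$ surjective. Let $\hX=X\times_A\C^m$ be the covering space with fundamental group $\Lambda$, and let $\hf=(\hf_1,\dots,\hf_m):\hX\to\C^m$ be the projection, which is proper. For $t\in\C^m$ we put
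\[
\alpha_t=\sum_{l=1}^m t_l\,f^*dz_l .
\]

\begin{main}\label{B}
Suppose that $\alpha_t$ has finitely many zeros for every $t\ne 0$, and that at least one of these forms has a zero. Then $\hX$ is homotopy equivalent to a finite complex with infinitely many $n$-cells attached, and $H_n(\hX,\Q)$ is infinite dimensional. If $X$ is aspherical, $\Lambda$ is therefore of type $\F_{n-1}$ and $H_n(\Lambda,\Q)$ is infinite dimensional.
\end{main}

Theorem~\ref{B} is proved in Section~\ref{betti}. In Section~\ref{fibers} we give a condition under which $\Lambda$ is the fundamental group of a fiber of $f$. Here is how the arguments relate to earlier work.

\noindent$\bullet$ For $m=1$, Theorem~\ref{B} is the genus one case of the main theorem of~\cite{np}, and we use the idea of that paper. The cover $\hX$ is exhausted by compact sets, each obtained from the previous one by attaching $n$-cells. The $(n-1)$-st Betti number cannot drop forever, so eventually every new cell creates a new $n$-cycle. Exhaustions of this kind go back to~\cite{bb,dps,kapovich}. The new difficulty for $m\ge 2$ is that the critical locus of $f$ may have positive dimension, and that the zeros of $\alpha_t$ can collide as $t$ varies.

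\noindent$\bullet$ When $X$ is K\"ahler and aspherical, property $\F_{n-1}$ in Theorem~\ref{B} also follows from the results of~\cite{lp1} on Bieri--Neumann--Strebel--Renz invariants.

\noindent$\bullet$ Hyperbolic groups mapping onto $\Z^2$ with kernel of type $\F_{n-1}$ but not $\F_n$ are constructed in~\cite{lp2}. For $n=3$, free abelian quotients of every rank appear in~\cite{kl}. Neither construction requires the homomorphism to be induced by a holomorphic map, which is the source of the K\"ahler property here.

\noindent$\bullet$ The index estimate of Section~\ref{fibers} is modeled on that of Andreotti and Frankel~\cite{af}. Related descriptions of fundamental groups of fibers of maps to tori appear in~\cite{llosa2}.

\noindent$\bullet$ The arithmetic input is Liu's description of the Albanese varieties of unitary Shimura varieties~\cite{liu}, which follows work of Shimura~\cite{shimura1} and of Murty and Ramakrishnan~\cite{mr}. We quote it as Theorem~\ref{liu}. Translating a $1$-form by the commensurator in order to generate the cotangent bundle is an idea used in~\cite{eyssidieux,lp1}. We apply it to jets of every order.

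\subsection{Lattices of the simplest type}\label{lattices}

Let $K$ be a CM field of degree $2d\ge 4$, with totally real subfield $K_0$. Let $V$ be a Hermitian space of dimension $n+1$ over $K$, of signature $(n,1)$ at one real place of $K_0$ and positive definite at the others. Write $\mathrm{U}(V)$ for its group of $K$-linear isometries. The stabilizer in $\mathrm{U}(V)$ of an $\mathcal{O}_K$-lattice projects to a cocompact lattice of $\PU(n,1)$. Any lattice commensurable with this one is \emph{of the simplest type, with field $K$}. It is a \emph{congruence lattice} if it contains the image of a principal congruence subgroup.

A \emph{CM type} of $K$ is a set $\Phi$ of embeddings $K\to\C$ containing one member of each conjugate pair. The group $\mathrm{Aut}(\C)$ permutes the $2^d$ CM types, and the fixed field of the stabilizer of $\Phi$ is the \emph{reflex field} of $\Phi$. It is a CM field, and we write its degree as $2g(\Phi)$. This degree is the size of the orbit of $\Phi$, so $g(\Phi)\le 2^{d-1}$.

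\begin{main}\label{C}
Let $n\ge 2$, and let $\Gamma<\PU(n,1)$ be a lattice of the simplest type with field $K$. Let $\Phi$ be a CM type of $K$ and let $m$ be a positive multiple of $g(\Phi)$. Then $\Gamma$ has a torsion-free finite index subgroup $\Gamma_0$ and a surjection $\Gamma_0\to\Z^{2m}$ whose kernel $\Lambda$ has the following properties.
\begin{enumerate}
\item The group $\Lambda$ is of type $\F_{n-1}$, and $H_n(\Lambda,\Q)$ is infinite dimensional.
\item If $m\le n-2$, then $\Lambda$ is the fundamental group of a smooth projective subvariety of $\Gamma_0\backslash\B$ of dimension $n-m$.
\end{enumerate}
\end{main}

For a fixed field $K$, the conclusion of Theorem~\ref{A} thus holds in a finite index subgroup of \emph{every} lattice of the simplest type once $n\ge 2^{d-1}+2$. We can also say exactly when the torus can be an elliptic curve.

\begin{main}\label{D}
Let $n\ge 2$, and let $\Gamma<\PU(n,1)$ be a torsion-free congruence lattice of the simplest type with field $K$. The following are equivalent.
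\begin{enumerate}
\item The field $K$ contains an imaginary quadratic field.
\item Some congruence cover of $\Gamma\backslash\B$ has a nonconstant holomorphic map to an elliptic curve.
\item Some congruence cover of $\Gamma\backslash\B$ has an irrational pencil over an elliptic curve all of whose critical points are nondegenerate.
\end{enumerate}
\end{main}

In dimension two, such a pencil was known on the Cartwright--Steger surface~\cite{cky,ky}. Theorem~\ref{D} provides examples in every dimension. Theorems~\ref{A}, \ref{C} and~\ref{D} are proved in Section~\ref{examples}.

\section{Growth of the middle Betti number over a torus}\label{betti}

This section contains the proof of Theorem~\ref{B}. Fix a Hermitian metric on $X$ and lift it to $\hX$. The function $u=|\hf|$ is proper. It is smooth where it is positive, and there
\begin{equation}\label{du}
du(x)=\re\alpha_{t(x)}(x),\qquad\text{with}\quad t(x)=\overline{\hf(x)}\,/\,|\hf(x)|.
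\end{equation}
The unit vector $t(x)$ varies slowly when $u(x)$ is large. This allows us to make $u$ pluriharmonic near its critical points.

\medskip
\noindent\textbf{Observation.} There is a continuous function $\psi:\hX\to\R$, with $\psi-u$ bounded, which has the following properties outside a compact set.
\begin{enumerate}
\item[(a)] It is smooth, and $|d\psi-du|$ tends to $0$ at infinity.
\item[(b)] Near each of its critical points, it is the real part of a holomorphic function with a nondegenerate critical point there.
\end{enumerate}

We construct $\psi$ in three steps. Fix $\eta>0$ smaller than the injectivity radius of $X$.

\smallskip
\noindent\emph{Step 1. The region where $du$ is small has small components.} There is $\delta>0$ such that, for every unit vector $t$, each connected subset of
\[
\{x\in X : |\re\alpha_t(x)|\le 2\delta\}
\]
has diameter less than $\eta$. Otherwise we would find unit vectors $t_i$ and compact connected sets $C_i$ of diameter at least $\eta$, with $\sup_{C_i}|\re\alpha_{t_i}|\to 0$. Along a subsequence, $t_i$ converges to a unit vector $t$ and $C_i$ converges in the Hausdorff topology. The limit is a connected set of diameter at least $\eta$ on which $\alpha_t$ vanishes. This contradicts the finiteness of the zero set of $\alpha_t$.

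For $x\in\hX$ with $u(x)>0$, consider the pluriharmonic function
\[
\ell_x=\re\sum_{l} t_l(x)\,\hf_l .
\]
It satisfies $\ell_x(x)=u(x)$ and $d\ell_x=\re\alpha_{t(x)}$. Since $X$ is compact, $d\hf$ is bounded. So when $u(x)$ is large we have $|t(y)-t(x)|=O(1/u(x))$ for $y$ in the closed ball $B(x,\eta)$. By~\eqref{du} there are constants $c$ and $R$ such that
\begin{equation}\label{close}
|\ell_x-u|+|d\ell_x-du|\le c/u(x)\quad\text{on } B(x,\eta),\ \text{ whenever } u(x)\ge R.
\end{equation}
Enlarge $R$ so that $c/R\le\delta$ and so that $u\ge 1$ on all these balls.

Let $\Omega$ be the open set where $u>0$ and $|du|<\delta$. Call a component $C$ of $\Omega$ \emph{far} if it contains a point with $u\ge R$, and choose one such point $x_C$. Then $C\subset B(x_C,\eta)$. If not, some path in $C\cap B(x_C,\eta)$ joins $x_C$ to the boundary of the ball. By~\eqref{close} we have $|\re\alpha_{t(x_C)}|\le 2\delta$ along this path. Its image in $X$ has diameter at least $\eta$, contrary to the choice of $\delta$.

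\smallskip
\noindent\emph{Step 2. Making the function pluriharmonic on these components.} Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1/4]$ and to $0$ on $[1/2,\infty)$. Define
\[
\psi_0=u+\chi\big(|du|^2/\delta^2\big)\,(\ell_{x_C}-u)\quad\text{on each far component } C,
\]
and $\psi_0=u$ elsewhere. The support of the cutoff lies in $\Omega$, so $\psi_0$ is smooth where $u>0$. By~\eqref{du}, the function $|du|^2$ has bounded differential on $\{u\ge 1\}$. Together with~\eqref{close}, this gives
\[
|\psi_0-u|+|d\psi_0-du|=O(1/u).
\]
Hence a critical point of $\psi_0$ at which $u$ is large enough satisfies $|du|<\delta/2$. It lies in a far component $C$, and $\psi_0=\ell_{x_C}$ near it. Now $\ell_{x_C}$ is the real part of a holomorphic function with differential $\alpha_{t(x_C)}$, and this form has isolated zeros. So, outside a compact set, the critical points of $\psi_0$ form a closed discrete set.

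\smallskip
\noindent\emph{Step 3. Making the critical points nondegenerate.} Surround these critical points by a locally finite family of disjoint closed coordinate balls $U_1,U_2,\dots$. Take them so small that $\psi_0=\re w_j$ on $U_j$, where $w_j$ is holomorphic and has the center as its only critical point. Let $\rho_j$ be a cutoff function supported in the interior of $U_j$ and equal to $1$ near a smaller concentric ball $U_j'$.

Replace $\psi_0$ on $U_j$ by $\re(w_j-\rho_j\lambda_j)$, where the linear form $\lambda_j$ is a regular value of $dw_j$. If $\lambda_j$ is small enough, the new function has no critical point in $U_j\setminus U_j'$, and the change has $C^1$ norm less than $1/j$. The critical points of $w_j-\lambda_j$ are nondegenerate. The resulting function $\psi$ satisfies (a) and (b), which proves the Observation.

\begin{prop}\label{cells}
The space $\hX$ is an increasing union of compact manifolds with boundary $\hX_1\subset\hX_2\subset\cdots$ such that, up to homotopy, $\hX_{k+1}$ is obtained from $\hX_k$ by attaching $e_k$ cells of dimension $n$, with $0<e_k<\infty$.
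\end{prop}

\begin{proof}
We first show that $\psi$ has critical points arbitrarily far out. Choose a unit vector $t_0$ such that $\alpha_{t_0}$ has a zero, and a closed coordinate ball $D\subset X$ centered at this zero and containing no other. An isolated zero of a holomorphic form has positive index~\cite[Appendix B]{milnor2}. So $\re\alpha_{t_0}$ has nonzero degree on $\partial D$.

Fix a lift $\widehat D\subset\hX$ of $D$. Choose $v_i\in L$ at bounded distance from $i\,\overline{t_0}$, for $i=1,2,\dots$, and let $\widehat D_i$ be the image of $\widehat D$ under the deck transformation $v_i$. On $\widehat D_i$ the vector $t(x)$ converges uniformly to $t_0$. By~\eqref{du} and (a), the form $d\psi|_{\widehat D_i}$, viewed on $D$, converges uniformly to $\re\alpha_{t_0}$. For large $i$ it has nonzero degree on the boundary, so it vanishes somewhere in $\widehat D_i$.

The function $\psi$ is proper and bounded below. Choose $c_1$ so large that (a) and (b) hold on $\{\psi\ge c_1\}$. The critical points in this region are nondegenerate. They have index $n$, because $\psi$ has the local form $\mathrm{const}+\re(z_1^2+\dots+z_n^2)$. We may choose regular values $c_1<c_2<\cdots$ tending to infinity, with at least one critical value between any two consecutive ones. Morse theory~\cite[\S 3]{milnor1} shows that the sets $\hX_k=\{\psi\le c_k\}$ have the required properties.
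\end{proof}

The first assertion of Theorem~\ref{B} follows. For the second, we run the argument of~\cite{np}. With rational coefficients, the pair $(\hX_{k+1},\hX_k)$ gives an exact sequence
\[
0\to H_n(\hX_k)\to H_n(\hX_{k+1})\to\Q^{e_k}\to H_{n-1}(\hX_k)\to H_{n-1}(\hX_{k+1})\to 0 .
\]
The integers $b_{n-1}(\hX_k)$ form a nonincreasing sequence, so they are constant for $k\ge k_0$. For such $k$ the map on $H_{n-1}$ is an isomorphism, and therefore
\[
b_n(\hX_{k+1})=b_n(\hX_k)+e_k>b_n(\hX_k).
\]
The space $H_n(\hX)$ is the direct limit of the spaces $H_n(\hX_k)$ along injective maps, so it is infinite dimensional.

If $X$ is aspherical, then $\hX$ is a classifying space for $\Lambda$, and it has the homotopy type of a complex with finite $(n-1)$-skeleton. This completes the proof of Theorem~\ref{B}.

\section{Fundamental groups of the fibers}\label{fibers}

We keep the notation of Section~\ref{tori}, but replace the hypotheses of Theorem~\ref{B} by the following condition.
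\begin{itemize}
\item[(T)] The section $(x,t)\mapsto\alpha_t(x)$ of the pullback of $\Omega^1_X$ to $X\times(\C^m\setminus\{0\})$ is transverse to the zero section.
\end{itemize}
For $m=1$, it says that the critical points of $f$ are nondegenerate.

\begin{prop}\label{fiber}
Assume {\rm (T)} and $m\le n-1$. For almost every $a\in\C^m$, the fiber $F_a=\hf^{-1}(a)$ is a nonempty connected complex manifold of dimension $n-m$. Up to homotopy, $\hX$ is obtained from it by attaching cells of dimension at least $n-m+1$. In particular $\pi_1(F_a)\cong\Lambda$ if $m\le n-2$.
\end{prop}

\begin{proof}
Consider the proper function $\varphi_a=|\hf-a|^2$. Its $(1,0)$-differential at $x$ is $\alpha_t(x)$, where $t=\overline{\hf(x)-a}$. The map $(x,a)\mapsto(x,t)$ is a diffeomorphism from $\{(x,a):\hf(x)\ne a\}$ onto $\hX\times(\C^m\setminus\{0\})$. So (T) and the parametric transversality theorem show that, for almost every $a$, the critical points of $\varphi_a$ outside $F_a$ are nondegenerate. We fix such an $a$ which is also a regular value of $\hf$.

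Let $x\notin F_a$ be a critical point of $\varphi_a$, of index $\nu$. Some $\alpha_t$ with $t\ne 0$ vanishes at $x$. Hence $W=\ker d\hf_x$ has complex dimension at least $n-m+1$. Near $x$ we have
\[
\varphi_a=\varphi_a(x)+2\re\sum_l t_l\big(\hf_l-\hf_l(x)\big)+|\hf-\hf(x)|^2 .
\]
The Hessian at $x$ is therefore a positive multiple of $\re q(v)+|d\hf_x(v)|^2$, for some complex quadratic form $q$. On $W$ it changes sign when $v$ is replaced by $\sqrt{-1}\,v$.

Let $P$ be a real subspace of codimension $\nu$ on which the Hessian is positive definite. Then $P\cap W$ has real dimension at least $2\dim_\C W-\nu$, and the Hessian is negative definite on $\sqrt{-1}\,(P\cap W)$. Thus $2\dim_\C W-\nu\le\nu$, and
\[
\nu\ge\dim_\C W\ge n-m+1\ge 2.
\]

In particular $\varphi_a$ has no local minimum outside $F_a$, so $F_a$ is nonempty. Since $a$ is a regular value of the proper map $\hf$, a small sublevel set of $\varphi_a$ retracts onto $F_a$ by deformation. Morse theory now gives the cell decomposition. Attaching cells of dimension at least $2$ does not change the set of components, so $F_a$ is connected. Attaching cells of dimension at least $3$ does not change the fundamental group.
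\end{proof}

The covering map identifies $F_a$ with a fiber of $f$. So $F_a$ is projective whenever $X$ is.

\section{Examples built from arithmetic ball quotients}\label{examples}

We return to the setting of Section~\ref{lattices}, with $n\ge 2$. The image $G$ of $\mathrm{U}(V)$ in $\PU(n,1)$ is dense, by real approximation. It commensurates every lattice of the simplest type attached to $V$. Congruence lattices are stable under conjugation by $G$ and under finite intersections.

We first find one nonconstant map from a ball quotient to an abelian variety of dimension $g(\Phi)$. We then combine its translates under $G$ into a map satisfying the hypotheses of both Theorem~\ref{B} and Proposition~\ref{fiber}.

A unitary character $\mu$ of $\mathbb{A}_K^\times/K^\times$ is \emph{conjugate symplectic} if its restriction to $\mathbb{A}_{K_0}^\times$ is the quadratic character of $K/K_0$. It has \emph{weight one} if its archimedean component is
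\[
z\mapsto\prod_{\sigma\in\Phi_\mu}|\sigma(z)|/\sigma(z)
\]
for a CM type $\Phi_\mu$. For a sufficiently small compact open subgroup $U$ of the finite adelic unitary group of $V$, let $\mathrm{Sh}_U$ be the associated complex Shimura variety. It is a finite disjoint union of quotients of $\B$ by torsion-free congruence lattices.

\begin{thm}[Liu {\cite[Definition 4.5, Theorem 4.18, Corollary 4.20]{liu}}]\label{liu}
Assume $\dim_K V\ge 3$. The product of the Albanese varieties of the components of $\mathrm{Sh}_U$ is isogenous to
\[
\prod_\mu A_\mu^{\,d(\mu,U)},
\]
where $\mu$ runs over representatives of the Galois orbits of conjugate symplectic characters of weight one. Here $A_\mu$ is an abelian variety with complex multiplication, whose CM type is induced from the reflex type on the reflex field of $\Phi_\mu$. The exponent $d(\mu,U)$ is the dimension of the space of $U$-fixed vectors in a nonzero smooth representation that depends only on $V$ and $\mu$, namely a sum of oscillator representations.
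\end{thm}

In particular, for each $\mu$ the exponent $d(\mu,U)$ is positive when $U$ is small enough. A reflex type is primitive~\cite[\S 8]{shimura2}. So $A_\mu$ is isogenous to a power of a simple abelian variety of dimension $g(\Phi_\mu)$, whose endomorphism algebra is a CM field of degree $2g(\Phi_\mu)$.

Every CM type $\Phi$ is of the form $\Phi_\mu$. To see this, extend the quadratic character of $K/K_0$ to a unitary character $\mu_0$ of $\mathbb{A}_K^\times/K^\times$. The desired archimedean component differs from that of $\mu_0$ by a character of the compact group $(K\otimes\R)^\times/(K_0\otimes\R)^\times$. This group embeds in $\mathbb{A}_K^\times/K^\times\mathbb{A}_{K_0}^\times$, so that character extends, and we multiply $\mu_0$ by the extension. We conclude:

\medskip
\noindent\textbf{Observation.} For every CM type $\Phi$ there are a torsion-free congruence lattice $\Gamma_1$, a simple abelian variety $A_0$ of dimension $g(\Phi)$ with complex multiplication, and a nonconstant holomorphic map $h:\Gamma_1\backslash\B\to A_0$.
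\medskip

To put the translates of $h$ in general position we need two lemmas on jets. Throughout, jets of functions are taken modulo constants.

\begin{lem}\label{span}
Let $w$ be a nonconstant holomorphic function on $\B$. For every $x\in\B$ and $k\ge 1$, the $k$-jets at $x$ of the functions $w\circ\gamma$, $\gamma\in G$, span the space of all holomorphic $k$-jets.
\end{lem}

\begin{proof}
Let $\mathcal{V}$ be the closed linear span of the constants and of the functions $w\circ\gamma$, for the topology of locally uniform convergence. It suffices to show that $\mathcal{V}$ contains all polynomials. Since $G$ is dense, $\mathcal{V}$ is invariant under $\PU(n,1)$, and hence under its Lie algebra.

Averaging over scalar rotations against a character shows that $\mathcal{V}$ contains each homogeneous component of $w$. One of these components is nonzero and has degree $j\ge 1$. The group $\mathrm{U}(n)$ acts irreducibly on the homogeneous polynomials of each degree, so $\mathcal{V}$ contains all those of degree $j$.

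Put $\mathcal{E}=\sum z_i\partial_i$. The Lie algebra contains the vector fields $\partial_1-z_1\mathcal{E}$ and $\sqrt{-1}\,(\partial_1+z_1\mathcal{E})$. So $\mathcal{V}$ is stable under $\partial_1$ and $z_1\mathcal{E}$. These operators send $z_1^j$ to $jz_1^{j-1}$ and $jz_1^{j+1}$. By induction, $\mathcal{V}$ contains the homogeneous polynomials of every degree.
\end{proof}

The second lemma is a special case of results of Tougeron~\cite{tougeron}. We include its short proof. Let $\mathcal{O}$ be the ring of holomorphic germs at $0\in\C^n$ and $\mathfrak{m}$ its maximal ideal. For $w\in\mathcal{O}$, let $J(w)$ be the ideal generated by the partial derivatives of $w$, and put
\[
d_k(w)=\dim\mathcal{O}/(J(w)+\mathfrak{m}^k).
\]
This number depends only on the $k$-jet of $w$. The condition $d_k\ge k$ defines a closed algebraic cone $\Sigma_k$ in the space of $k$-jets, which is invariant under changes of coordinates.

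\begin{lem}\label{codim}
If $0$ is a nonisolated critical point of $w$, then the $k$-jet of $w$ lies in $\Sigma_k$ for every $k$. The codimension of $\Sigma_k$ tends to infinity with $k$.
\end{lem}

\begin{proof}
We have $0=d_0\le d_1\le\cdots$. If $d_j=d_{j+1}$, Nakayama's lemma gives $\mathfrak{m}^j\subset J(w)$. In that case the sequence is constant from $j$ on, and $0$ is a regular point or an isolated critical point. This proves the first assertion. It also shows that, for $k'\ge k$, the set $\Sigma_{k'}$ lies in the preimage of $\Sigma_k$ under truncation.

Let $p$ be a polynomial of degree at most $k$. The polynomial $b=\sum z_i^{k+1}$ has an isolated critical point, so $b\notin\Sigma_{k'}$ for all large $k'$. As $\Sigma_{k'}$ is a closed cone, $p+s^{-1}b\notin\Sigma_{k'}$ for small $s\ne 0$. This polynomial has $k$-jet $p$.

Apply this to one point $p$ in each irreducible component of $\Sigma_k$. For large $k'$, the set $\Sigma_{k'}$ then contains the preimage of no component of $\Sigma_k$. These preimages are irreducible, so the codimension of $\Sigma_{k'}$ is strictly larger than that of $\Sigma_k$.
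\end{proof}

\begin{prop}\label{generic}
Let $\Gamma$, $\Phi$ and $m$ be as in Theorem~\ref{C}. There are a torsion-free finite index subgroup $\Gamma_0<\Gamma$ and a holomorphic map $f$ from $X=\Gamma_0\backslash\B$ to an abelian variety of dimension $m$ such that:
\begin{enumerate}
\item $f_*$ is surjective;
\item $\alpha_t$ has finitely many zeros for every $t\ne 0$;
\item condition {\rm (T)} holds.
\end{enumerate}
If $\Gamma$ is a congruence lattice, so is $\Gamma_0$.
\end{prop}

\begin{proof}
Write $g=g(\Phi)$ and $m=rg$, and take $\Gamma_1$, $A_0$ and $h$ from the Observation above. We can write $A_0=\C^g/L_0$ so that each $a\in\mathrm{End}(A_0)$ acts by a diagonal matrix with entries $\sigma_1(a),\dots,\sigma_g(a)$. The map $(\sigma_1,\dots,\sigma_g)$ embeds $\mathrm{End}(A_0)$ as a lattice in $\C^g$.

Lift $h$ to $(h_1,\dots,h_g):\B\to\C^g$. Since $A_0$ is simple, the Albanese variety of $\Gamma_1\backslash\B$ maps onto it. So no $h_j$ is constant. By Lemma~\ref{codim}, we can fix $k\ge 1$ such that $\Sigma_k$ has codimension at least $n+m$.

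\smallskip
\noindent\emph{Choice of the cover.} Take a compact set in $\B$ whose $\Gamma_1$-translates cover $\B$. By Lemma~\ref{span} and compactness, there is a finite set $S_0\subset G$ such that, for each $j$, the functions $h_j\circ\gamma$ with $\gamma\in S_0$ span the $k$-jets at every point of this compact set. Let $S$ be a set of representatives of $\Gamma_1\backslash\Gamma_1S_0\Gamma_1$. It is finite because $G$ commensurates $\Gamma_1$.

Modulo constants, $\Gamma_1$ permutes the functions $h_j\circ\gamma$ with $\gamma\in S$. So, for each $j$, these functions span the $k$-jets at every point of $\B$. Put
\[
\Gamma_0=\Gamma\cap\Gamma_1\cap\bigcap_{\gamma\in S}\gamma^{-1}\Gamma_1\gamma,\qquad X=\Gamma_0\backslash\B .
\]
For $\gamma\in S$, the map $x\mapsto h(\gamma x)$ descends to a holomorphic map $X\to A_0$.

\smallskip
\noindent\emph{A linear family of forms.} Let $\mathcal{P}$ be the vector space of arrays $c=(c_{ij\gamma})$ of complex numbers, indexed by $1\le i\le r$, $1\le j\le g$ and $\gamma\in S$. For $c\in\mathcal{P}$ and $t=(t_{ij})\in\C^m$, set
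\[
w^c_t=\sum_{i,j,\gamma}t_{ij}\,c_{ij\gamma}\;h_j\circ\gamma,\qquad \alpha^c_t=dw^c_t .
\]
The form $\alpha^c_t$ descends to $X$. By the choice of $S$,
\begin{equation}\label{onto}
\text{for each $x$ and each $t\ne 0$, the linear map $c\mapsto(k\text{-jet of }w^c_t\text{ at }x)$ is onto.}
\end{equation}

Consider two closed analytic subsets of $X\times\mathbb{P}^{m-1}\times\mathcal{P}$. The set $Z_1$ consists of the triples $(x,[t],c)$ such that the $k$-jet of $w^c_t$ at $x$ lies in $\Sigma_k$. The set $Z_2$ consists of those for which the section $(x',t')\mapsto\alpha^c_{t'}(x')$ vanishes at $(x,t)$ and is not transverse to the zero section there. The projection to $\mathcal{P}$ is proper, so the images of $Z_1$ and $Z_2$ are closed analytic sets. They are cones, hence algebraic by Chow's theorem.

Neither image is all of $\mathcal{P}$. By~\eqref{onto}, the fibers of $Z_1$ over $X\times\mathbb{P}^{m-1}$ have codimension at least $n+m$ in $\mathcal{P}$, while $X\times\mathbb{P}^{m-1}$ has dimension $n+m-1$. So $\dim Z_1<\dim\mathcal{P}$. Again by~\eqref{onto}, the section $(x,t,c)\mapsto\alpha^c_t(x)$ is transverse to the zero section for $t\ne0$. So the image of $Z_2$ has measure zero, by the parametric transversality theorem.

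\smallskip
\noindent\emph{Choice of the map.} The arrays of the form
\[
c_{ij\gamma}=\sigma_j(a_{i\gamma}),\qquad a_{i\gamma}\in\mathrm{End}(A_0),
\]
form a lattice in $\mathcal{P}$. This is where complex multiplication is used. A lattice is Zariski dense, so one of these arrays $c$ avoids the images of $Z_1$ and $Z_2$. Define
\[
f:X\to A_0^{\,r},\qquad f(x)=\Big(\sum_{\gamma\in S}a_{i\gamma}\,h(\gamma x)\Big)_{1\le i\le r}.
\]
The forms $\alpha_t$ attached to $f$ are exactly the forms $\alpha^c_t$. Since $c$ avoids the image of $Z_1$, Lemma~\ref{codim} shows that their zeros are isolated for $t\ne 0$. This gives (2). Since $c$ avoids the image of $Z_2$, we get (3).

For $t\ne 0$ the form $\re\alpha_t$ is nonzero. It is not exact, since a pluriharmonic function on $X$ is constant. So $f^*$ is injective on real cohomology in degree one, and the image of $f_*$ has finite index in $\pi_1(A_0^{\,r})$. Lift $f$ to the corresponding finite cover of $A_0^{\,r}$. This achieves (1) without changing the forms $\alpha_t$.
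\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Take $\Gamma_0$ and $f$ from Proposition~\ref{generic}. The manifold $X$ is projective and aspherical, and $f_*$ maps $\Gamma_0$ onto a group isomorphic to $\Z^{2m}$. The Euler characteristic of a compact ball quotient is nonzero, by Hirzebruch's proportionality principle. So every holomorphic $1$-form on $X$ has a zero. Theorem~\ref{B} now gives the first assertion, and Proposition~\ref{fiber} gives the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
We first check that (1) holds if and only if $g(\Phi)=1$ for some $\Phi$. Suppose that $K$ contains an imaginary quadratic field. The extensions to $K$ of one embedding of that field form a CM type whose orbit has two elements. Conversely, suppose that $g(\Phi)=1$, and let $k'$ be the reflex field of $\Phi$, which is imaginary quadratic. Then $\mathrm{Aut}(\C/k')$ preserves $\Phi$, so it is not transitive on the embeddings of $K$. Hence $K\otimes_\Q k'$ is not a field, and $k'$ embeds in $K$.

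Assume (1). Proposition~\ref{generic} with $m=1$ gives a map from a congruence cover to an elliptic curve, with nondegenerate critical points. By Proposition~\ref{fiber} its general fiber is connected. By Stein factorization all its fibers are connected, so (3) holds. Clearly (3) implies (2).

Assume (2). The cover in question is itself covered by a component of $\mathrm{Sh}_U$ for some small $U$. The Albanese variety of this component then has an elliptic curve as a quotient. By Theorem~\ref{liu}, this curve is isogenous to the simple factor of some $A_\mu$. So $g(\Phi_\mu)=1$, and (1) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Take $K=\Q(\sqrt{-1},\sqrt2)$ and the Hermitian form
\[
|z_1|^2+\dots+|z_n|^2-\sqrt2\,|z_0|^2 .
\]
As $K$ contains $\Q(\sqrt{-1})$, it has a CM type with $g(\Phi)=1$. Apply Theorem~\ref{C} with $m=1\le n-2$. The group $\Gamma_0$ is hyperbolic, being the fundamental group of a closed negatively curved manifold. Its subgroup $\Lambda$ has the required properties.
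\end{proof}

\begin{rem}
The projective groups of Theorem~\ref{C} are torsion-free and contain no copy of $\Z^2$. Being infinite normal subgroups of lattices, they are Zariski dense in $\PU(n,1)$ and their limit set is the whole sphere, although they have infinite covolume. By the Lefschetz hyperplane theorem, each of them is the fundamental group of a smooth projective surface.
\end{rem}

\begin{rem}
For given $\Gamma$ and $m$, Theorem~\ref{C} yields infinitely many isomorphism classes of groups $\Lambda$. Indeed, the integer $k$ in the proof of Proposition~\ref{generic} can be taken arbitrarily large. By~\eqref{onto}, the number $b_1(\Gamma_0)$ then tends to infinity, and $b_1(\Lambda)\ge b_1(\Gamma_0)-2m$.
\end{rem}

\begin{rem}
Our method does not decide whether a hyperbolic group can contain a nonhyperbolic K\"ahler group that is of type $\F_\ell$ for all $\ell$. It also gives no K\"ahler subgroup with exotic finiteness properties when $g(\Phi)>n-2$ for every CM type $\Phi$ of $K$.
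\end{rem}

\end{document}
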